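\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\zz}{\mathbf{z}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\YY}{\mathbf{Y}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Counting rational points on quartic surfaces]{Counting rational points on quartic surfaces containing a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

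\begin{abstract}
For every non-singular quartic surface over $\QQ$ that contains a rational line, a power saving is obtained over Salberger's bound $O(B^{3/2+\eps})$ for the number of rational points of height at most $B$ outside the lines. For the equation $x^4+y^4=z^4+w^4$ the exponent $3/2$ is reduced to $1.4229\ldots$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

Let $X\subset\PP^3$ be a non-singular quartic surface defined over $\QQ$. It is a K3 surface and contains only finitely many lines, whose complement we denote by $U$. The height $H(P)$ of a rational point $P$ in projective space is the maximum norm $|\xx|$ of a primitive integer vector $\xx$ representing it. This paper is about the size of
$$
N(U,B)=\#\{P\in U(\QQ): H(P)\leq B\}.
$$
The conjectures of Batyrev and Manin \cite{BM} predict that, for each $\eps>0$, all but $O(B^\eps)$ of these points lie on a finite set of curves independent of $B$. Since a conic contributes $O(B)$ points, one expects that
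\begin{equation}\label{eq:conj}
N(U,B)=O(B^{1+\eps}).
\end{equation}
Here and below, implied constants may depend on $X$ and $\eps$, and the value of $\eps$ may change from one occurrence to the next.

Heath-Brown \cite{HB02} used his $p$-adic form of the determinant method of Bombieri and Pila \cite{BP} to prove that $N(U,B)=O(B^{16/9+\eps})$. The global determinant method of Salberger \cite{Sal} leads to the exponent $\max\{1,3/\sqrt d\}$ for non-singular surfaces of degree $d$ in $\PP^3$, and hence to
\begin{equation}\label{eq:sal}
N(U,B)=O(B^{3/2+\eps}).
\end{equation}
For a cubic surface, a rational line (that is, a line defined over $\QQ$) gives a fibration into conics, and with three coplanar rational lines one can go well beyond the exponent $3/\sqrt d$ (see \cite{HB97} and \cite{BSJ}). On a quartic surface the corresponding fibres have genus one. Our first result shows that a single rational line is nevertheless enough to improve on \eqref{eq:sal}.

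\begin{theorem}\label{t:line}
Let $X\subset \PP^3$ be a non-singular quartic surface over $\QQ$ which contains a rational line. Then
$$
N(U,B)=O(B^{3/2-1/600}).
$$
\end{theorem}

This applies, for example, to the surface $G(x,y)=G(z,w)$, for any binary quartic form $G$ over $\QQ$ with non-zero discriminant.

The most familiar surface of this kind is
\begin{equation}\label{eq:fermat}
x^4+y^4=z^4+w^4,
\end{equation}
on which Euler found infinitely many non-trivial points. Greaves \cite{Gr} and Hooley \cite{Ho} bounded the number of non-trivial solutions by sieve methods, Hooley reaching the exponent $5/3$. As far as we know, \eqref{eq:sal} has remained the best estimate for this surface too. It contains eight rational lines, and these allow a much larger saving.

\begin{theorem}\label{t:fermat}
Let $\eps>0$ and let $X$ be the surface \eqref{eq:fermat}. Then
$$
N(U,B)=O(B^{\theta+\eps}),\quad\text{where}\quad \theta=1+\frac{3\sqrt6}{4}-\sqrt2=1.4229\ldots.
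$$
\end{theorem}

A solution of \eqref{eq:fermat} in positive integers lies on a line of $X$ only if $\{x,y\}=\{z,w\}$, as one sees from the list of lines in Section \ref{s:geom}. Summing over the greatest common divisor of the coordinates, we find that there are $O(B^{\theta+\eps})$ other solutions in positive integers up to $B$. Together with the elementary lattice point count for the region $x^4+y^4\leq Z$, this gives the following consequence. The exponent $\theta/4=0.3557\ldots$ replaces the exponent $3/8$ that comes from \eqref{eq:sal}.

\begin{corollary}
There are $O(Z^{\theta/4+\eps})$ integers up to $Z$ with two essentially different representations as a sum of two positive fourth powers. The number of integers up to $Z$ with at least one such representation is
$$
\frac{\Gamma(5/4)^2}{2\Gamma(3/2)}Z^{1/2}+O(Z^{\theta/4+\eps}).
$$
\end{corollary}

Neither theorem reaches the conjectured bound \eqref{eq:conj}. Both rest on the following idea. To a rational point and a rational line on $X$ we attach a modulus $Q$, which measures how close the point is to the line at all places of $\QQ$. We fix this modulus, at the cost of a factor $Q$, and pass to a model of $X$ on which the line is contracted to a node. The points under consideration now cluster around the node. Functions near a node are \emph{even} power series in two variables, and this makes the determinant method gain a factor $Q^{\sqrt2}$. Since $\sqrt2>1$ there is a net gain, and for moduli of the relevant size it outweighs the cost of changing the model.

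The paper is arranged as follows. Section \ref{s:cover} introduces the moduli and the contracted model, and contains our main technical result, Theorem \ref{t:cover}. It covers the points with given moduli by a small number of curves and isolated points. Theorems \ref{t:line} and \ref{t:fermat} are deduced in Section \ref{s:count}. Two results are used along the way and proved afterwards. Theorem \ref{t:det} is a form of Salberger's method for clustered points, and occupies Section \ref{s:det}. Theorem \ref{t:hilbert} bounds the number of points on a curve whose images in $\PP^1$ come from a given lattice, and is proved in Section \ref{s:hilbert}.

\section{Covering rational points by curves}\label{s:cover}

\subsection{Lines and moduli}\label{s:moduli}

Let $X$ be defined by a form $F\in\ZZ[x_0,\dots,x_3]$ and let $h$ be the class of a plane section. Any line $\ell\subset X$ has $h\cdot\ell=1$ and $\ell^2=-2$.

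Suppose that $\ell$ is rational. Choose a basis $u,v,y_1,y_2$ for the group of integral linear forms such that $\ell$ is given by $u=v=0$. Then
$$
F=uf-vg,
$$
for integral cubic forms $f,g$. The forms $u,v,f,g$ have no common zero in $\PP^3$, since such a zero would be a singular point of $X$. Thus we have a morphism
$$
\phi_\ell=[u,v]=[g,f]:X\to\PP^1,
$$
whose fibres are the plane cubics residual to $\ell$, of class $h-\ell$. On the affine cone over $X\setminus \ell$ there is a regular function $\tau=\tau_\ell$, homogeneous of degree $2$, such that
\begin{equation}\label{eq:tau}
g=\tau u,\qquad f=\tau v.
\end{equation}
For $P\in U(\QQ)$ with primitive representative $\xx$, we define $q_\ell(P)$ to be the denominator of the rational number $\tau_\ell(\xx)$, and we put
$$
r_\ell(P)=\max\{1,|\tau_\ell(\xx)|/|\xx|^2\}.
$$

From now on $N_0$ denotes a sufficiently divisible positive integer depending only on $X$. By the Nullstellensatz we may assume that
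$\gcd(u(\xx),v(\xx),f(\xx),g(\xx))$ divides $N_0$ for every primitive $\xx\in \ZZ^4$.

\begin{lemma}\label{l:moduli}
Let $\ell\neq\ell'$ be rational lines on $X$, let $P\in U(\QQ)$ and let $\bs\in\ZZ^2$ be a primitive representative of $\phi_\ell(P)$.
\begin{enumerate}[(i)]
\item We have $q_\ell(P)r_\ell(P)\asymp H(P)/H(\phi_\ell(P))$.
\item If $\ell$ and $\ell'$ are skew, then $\gcd(q_\ell(P),q_{\ell'}(P))\ll1$ and $\min\{r_\ell(P),r_{\ell'}(P)\}\ll1$.
\item If $\ell$ and $\ell'$ meet, then there is a primitive integral linear form $\Lambda$, independent of $P$, such that
$$
q_{\ell'}(P)\mid N_0\Lambda(\bs)\quad\text{and}\quad \Lambda(\bs)\ll |\bs|/r_{\ell'}(P).
$$
\end{enumerate}
Part (i) holds for any rational line $\ell$, whether or not there is a second one.
\end{lemma}

\begin{proof}
We evaluate all forms at $\xx$, write $q,r$ for $q_\ell(P),r_\ell(P)$, and use primes for the objects attached to $\ell'$. Let $e=\gcd(u,v)$, so that we may take $(u,v)=e\bs$. By \eqref{eq:tau} we have $e|\tau|=\gcd(f,g)\in \ZZ$. Hence $q\mid e$ and
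\begin{equation}\label{eq:fin}
e/q=\gcd(e,e\tau)=\gcd(u,v,f,g)\mid N_0.
\end{equation}
By compactness, the largest of $|u|/|\xx|$, $|v|/|\xx|$, $|f|/|\xx|^3$, $|g|/|\xx|^3$ has order of magnitude $1$. In view of \eqref{eq:tau} this says that
\begin{equation}\label{eq:inf}
e|\bs|=\max\{|u|,|v|\}\asymp |\xx|/r.
\end{equation}
These two relations give (i).

If the lines are skew, then $u,v,u',v'$ are linearly independent forms. Their values at the primitive vector $\xx$ are divisible by $\gcd(q,q')$ and have size $O(|\xx|/\min\{r,r'\})$. This gives (ii).

For (iii), let $\Lambda(u,v)=0$ be the plane containing both lines. The forms $\Lambda(u,v)$ and $\Lambda(g,f)$ vanish on $\ell'$, the latter by \eqref{eq:tau}. They therefore lie in the ideal $(u',v')$ of $\ZZ[x_0,\dots,x_3]$. Their values are $e\Lambda(\bs)$ and $e\tau\Lambda(\bs)$. It follows that these integers are multiples of $q'$, and that they are $O(|\xx|/r')$ and $O(|\xx|^3/r')$, respectively. Thus $q'\mid (e/q)\Lambda(\bs)$ and $er\Lambda(\bs)\ll|\xx|/r'$. We conclude by \eqref{eq:fin} and \eqref{eq:inf}.
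\end{proof}

\subsection{Contracting skew lines}\label{s:contract}

Let $\ell_1,\dots,\ell_n$ be pairwise skew rational lines on $X$, and write $\tau_i,q_i(P),r_i(P)$ for the quantities attached to $\ell_i$. Adjoining a function such as $\tau_i$ to the coordinate ring is the simplest case of the construction known as unprojection (see Papadakis and Reid \cite{PR}).

Near a point of a line $\ell$ at which $f\neq0$, the form $v$ is a local equation for $\ell$ on $X$ and $\tau=f/v$. The case $g\neq 0$ is similar. Hence $\tau_i$ is a section of $2h+\ell_i$ with no zero on $\ell_i$. It follows that
\begin{equation}\label{eq:psi}
\psi=[x_0^2,x_0x_1,\dots,x_3^2,\tau_1,\dots,\tau_n]:X\to\PP^{9+n}
\end{equation}
is a morphism, where all ten quadratic monomials are listed. It is birational onto its image, which is a surface of degree
$$
(2h+\ell_1+\dots+\ell_n)^2=16+2n.
$$
On clearing denominators we see that
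\begin{equation}\label{eq:hpsi}
H(\psi(P))\leq H(P)^2\prod_{i=1}^n q_i(P)r_i(P)
\end{equation}
for $P\in U(\QQ)$.

We need to describe $\psi$ near the lines. For a place $\nu$ of $\QQ$, let $|\cdot|_\nu$ be the usual absolute value, extended to $\overline{\QQ}_\nu$, and to vectors by taking the maximum. The \emph{norm} of a power series over $\QQ_\nu$ is the sum of the absolute values of its coefficients if $\nu=\infty$, and their supremum otherwise. This norm is submultiplicative. A power series is \emph{even} if all of its terms have even total degree.

Let $0<\rho<1$, and for the moment let $\psi:X\to\PP^M$ be any morphism over $\QQ$. We say that a set $S\subset X(\QQ)$ is \emph{$(\nu,\rho)$-clustered} if there are even power series $f_0,\dots,f_M\in\QQ_\nu[[Y_1,Y_2]]$ of norm at most $1$, one of which is the constant $1$, such that every $P\in S$ satisfies
$$
\psi(P)=[f_0(\YY),\dots,f_M(\YY)]
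$$
for some $\YY\in\overline{\QQ}_\nu^2$ with $|\YY|_\nu\leq\rho$.

\begin{lemma}\label{l:cluster}
Let $\psi$ be given by \eqref{eq:psi}. There are constants $c_\nu\geq1$, equal to $1$ for all but finitely many $\nu$, with the following property. For each $i$, each $\nu$ and each $t>c_\nu^2$, the set of $P=[\xx]\in U(\QQ)$ with
$$
|\tau_i(\xx)|_\nu\geq t|\xx|_\nu^2
$$
is $(\nu,c_\nu t^{-1/2})$-clustered.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{s:moduli} for $\ell=\ell_i$, and take $u,v,y_1,y_2$ as coordinates. Choose $\lambda\in\overline{\QQ}_\nu$ with $\lambda^2\tau(\xx)=1$ and put $\zz=\lambda\xx$. Then $\tau(\zz)=1$ and $|\zz|_\nu\leq t^{-1/2}$. By \eqref{eq:tau}, the vector $\zz$ satisfies
\begin{equation}\label{eq:implicit}
u=g(u,v,y_1,y_2),\qquad v=f(u,v,y_1,y_2).
\end{equation}
This system has a unique solution for $u,v$ as power series in $y_1,y_2$ without constant term. The solution is found by iteration and so has integer coefficients. Since $f,g$ are cubic forms, uniqueness shows that both series are odd.

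These series describe all solutions of \eqref{eq:implicit} near the origin. For $\nu=\infty$ this is the holomorphic implicit function theorem. For finite $\nu$ it holds throughout the region $|\zz|_\nu<1$, because the right hand side of \eqref{eq:implicit} strictly contracts distances in $(u,v)$ there. Thus, if $c_\infty$ is large enough, each product $z_jz_k$ is the value at $\YY=(y_1(\zz),y_2(\zz))$ of a fixed even power series over $\ZZ$ without constant term.

Now let $\ell'$ be another of our lines, with associated $u',v',\tau'$. The forms $u,v,u',v'$ are coordinates over $\QQ$ and $F$ vanishes on both lines. Hence
$$
F=\begin{pmatrix}u&v\end{pmatrix}\mathbf{M}\begin{pmatrix}u'\\v'\end{pmatrix},
$$
for a $2\times2$ matrix $\mathbf{M}$ of rational quadratic forms. In the identity $F=uf-vg$ the pair $(f,g)$ is unique up to adding a multiple of $(v,u)$, and likewise for $\ell'$. So there are rational quadratic forms $G,G'$ such that
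$$
\mathbf{M}\begin{pmatrix}u'\\v'\end{pmatrix}=(\tau+G)\begin{pmatrix}v\\-u\end{pmatrix},\qquad
\mathbf{M}^T\begin{pmatrix}u\\v\end{pmatrix}=(\tau'+G')\begin{pmatrix}v'\\-u'\end{pmatrix}
$$
on the cone over $U$. Multiplying the first relation by the adjugate of $\mathbf{M}$ and using the second, we obtain $(\tau+G)(\tau'+G')=-\det\mathbf{M}$. Therefore
$$
\tau'(\zz)=-G'(\zz)-\frac{\det\mathbf{M}(\zz)}{1+G(\zz)}.
$$
This too is an even power series in $\YY$ without constant term. Its coefficients lie in $\ZZ[1/N_0]$. The expansion is valid near the origin at every place, and on all of $|\zz|_p<1$ when $p\nmid N_0$.

We have now expressed every coordinate of $\psi(P)$ other than $\tau(\zz)=1$ by a series of this kind. For $p\nmid N_0$ we may take $c_p=1$. At each of the remaining places we substitute $\kappa\YY$ for $\YY$, where $\kappa\in\QQ_\nu^*$ is so small that all the series have norm at most $1$, and then take $c_\nu$ sufficiently large.
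\end{proof}

\subsection{The covering theorem}\label{s:cells}

Let $B\geq2$, let $q_1,\dots,q_n$ be positive integers and let $R_1,\dots,R_n\in\{1,2,4,\dots\}$. We call
$$
\left\{P\in U(\QQ):
\begin{array}{l}
B/2<H(P)\leq B\\
q_i(P)=q_i \text{ and } R_i\leq r_i(P)<2R_i \text{ for } 1\leq i\leq n
\end{array}
\right\}
$$
a \emph{cell} of \emph{modulus} $Q=\prod_iq_iR_i$. There are $O(Q_0^{1+\eps})$ cells of modulus at most $Q_0$. Hence, for fixed $\gamma>-1$, we have
\begin{equation}\label{eq:cells}
\sum_{\substack{\text{cells}\\ Q\leq Q_0}}Q^{\gamma}\ll Q_0^{1+\gamma+\eps}.
\end{equation}

Let us say that a set $S\subset X(\QQ)$ has a \emph{$W$-covering} if all but $O(B^\eps W^2)$ of its points lie on a union of $O(B^\eps W)$ curves in $X$, each of which is geometrically irreducible, defined over $\QQ$ and of degree $O(1)$. This is required for every $\eps>0$, with implied constants that may depend on $\eps$.

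\begin{theorem}\label{t:cover}
Let $\ell_1,\dots,\ell_n$ be pairwise skew rational lines on $X$. Then every cell of modulus $Q$ has a $W$-covering, with
$$
W=1+(B^2Q)^{3/(2\sqrt{16+2n})}\,Q^{-1/\sqrt2}.
$$
The implied constants do not depend on the cell.
\end{theorem}

We derive this from the next result, whose proof is postponed to Section \ref{s:det}. When $\Sigma$ is empty it is in essence a theorem of Salberger \cite{Sal}.

\begin{theorem}\label{t:det}
Let $\psi:X\to\PP^M$ be a morphism over $\QQ$ which is birational onto a surface of degree $d$. Let $A\geq 1$, let $q$ be a positive integer, and let $\Sigma$ be a subset of $\{\infty\}\cup\{p:p\mid q\}$. Suppose that $S\subset X(\QQ)$ is $(\nu,\rho_\nu)$-clustered for each $\nu\in\Sigma$, and that $H(\psi(P))\leq T$ for all $P\in S$. Put $\rho=\prod_{\nu\in\Sigma}\rho_\nu$ and assume that $1\leq T,q,\rho^{-1}\leq B^A$. Then $S$ has a $W$-covering, with
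$$
W=1+T^{3/(2\sqrt d)}\rho^{\sqrt2}.
$$
The implied constants depend only on $X,\psi,A$ and $\eps$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:cover}]
We may assume that the cell is non-empty, so that $Q\ll B^n$ by Lemma \ref{l:moduli}(i). Put $t_\infty=\max_iR_i$ and $t_p=\max_i|q_i|_p^{-1}$. Lemma \ref{l:moduli}(ii) gives
$$
\prod_\nu t_\nu=\lcm(q_1,\dots,q_n)\max_iR_i\asymp Q.
$$
Let $\Sigma$ be the set of places with $t_\nu>c_\nu^2$. By Lemma \ref{l:cluster} the cell is $(\nu,c_\nu t_\nu^{-1/2})$-clustered for each $\nu\in\Sigma$, and
$$
\rho=\prod_\nu\min\{1,c_\nu t_\nu^{-1/2}\}\asymp Q^{-1/2}.
$$
We now apply Theorem \ref{t:det} to the morphism \eqref{eq:psi}, with $d=16+2n$ and $q=q_1\cdots q_n$. By \eqref{eq:hpsi} we may take $T=2^nB^2Q$.
\end{proof}

For Theorem \ref{t:fermat} we must also make use of the moduli when counting points on the curves in the covering. The tool for this is the following uniform version of Hilbert's irreducibility theorem, which is proved in Section \ref{s:hilbert}.

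\begin{theorem}\label{t:hilbert}
Let $\ell\subset X$ be a rational line. Let $C\subset X$ be a geometrically irreducible curve over $\QQ$, of degree at most $\delta$, on which $\phi_\ell$ has degree $n\geq1$. Let $\Gamma\subset\ZZ^2$ be a lattice of rank $2$, let $\Omega\subset[-B,B]^2$ be a convex body which is symmetric about the origin, and put $V=\area(\Omega)/\det\Gamma$. Then there are
$$
O_\delta\big(B^\eps(1+V)^{1/n}\big)
$$
points $P\in C(\QQ)$ with $H(P)\leq B$ such that $\phi_\ell(P)$ has a representative in $\Gamma\cap\Omega$.
\end{theorem}

\section{Counting points on quartic surfaces}\label{s:count}

By dyadic summation it suffices to count the points with $B/2<H(P)\leq B$. In this section a \emph{curve} is a geometrically irreducible curve in $X$, defined over $\QQ$ and of degree $O(1)$, and \emph{genus} means geometric genus.

\subsection{Curves of small degree}\label{s:small}

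We use two estimates of Heath-Brown. By \cite[Thm.~5]{HB02}, an irreducible curve of degree $e$ in $\PP^3$ has $O_{e}(B^{2/e+\eps})$ rational points of height at most $B$. By \cite[Thm.~3]{HB02}, an irreducible integral ternary form of degree $e$ has
\begin{equation}\label{eq:box}
O_e\big(T_0^{-1/e^2}(B_1B_2B_3)^{1/e+\eps}\big)
\end{equation}
primitive zeros with $|x_i|\leq B_i$. Here $B_1,B_2,B_3\geq1$, and $T_0$ is the largest value at $(B_1,B_2,B_3)$ of a monomial occurring in the form. Both bounds are uniform in the coefficients.

A K3 surface in characteristic zero is not uniruled, so $X$ contains only finitely many curves of genus $0$ and given degree. The curves of genus $0$ therefore contribute $O(B^{1+\eps})$ to $N(U,B)$ in total. A curve of positive genus either has degree at least $4$ or is a plane cubic. In the second case the residual line $\ell$ is rational and the curve is a fibre of $\phi_\ell$.

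\begin{lemma}\label{l:crude}
Any $J$ curves together contain $O(B^{4/3+\eps}+JB^{5/9+\eps})$ points of $U(\QQ)$ with height at most $B$.
\end{lemma}

\begin{proof}
A curve of degree at least $4$ contributes $O(B^{1/2+\eps})$. It remains to treat the irreducible fibres of $\phi_\ell$, for each of the finitely many rational lines $\ell$. Consider the fibre above $[\lambda,\mu]$, where $\lambda,\mu$ are coprime integers with $\max\{|\lambda|,|\mu|\}=T$. The points in question have $(u,v)=t(\lambda,\mu)$ for a non-zero integer $t\ll B/T$, and $y_1,y_2\ll B$. The primitive vector $(t,y_1,y_2)$ is a zero of an irreducible cubic form, which must contain a monomial free of $t$. By \eqref{eq:box} there are $O(B^{2/3+\eps}T^{-1/3})$ such points. The $O(B^{2/3})$ fibres with $T\leq B^{1/3}$ thus contribute $O(B^{4/3+\eps})$, and each of the others contributes $O(B^{5/9+\eps})$.
\end{proof}

\subsection{Proof of Theorem \ref{t:line}}

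Let $\ell$ be a rational line on $X$. We first count the points with $q_\ell(P)r_\ell(P)\leq B^{2/7}$. They lie in cells for the single line $\ell$, of modulus $Q\leq B^{2/7}$. Theorem \ref{t:cover} applies to each of these cells with
$$
W\ll B^{1/\sqrt2}Q^{-1/(2\sqrt2)}.
$$
We sum over the cells using \eqref{eq:cells}, noting that
$$
\sqrt2+\frac27\Big(1-\frac1{\sqrt2}\Big)<1.498
\quad\text{and}\quad
\frac1{\sqrt2}+\frac27\Big(1-\frac1{2\sqrt2}\Big)<0.9.
$$
It follows that all but $O(B^{1.498})$ of our points lie on $O(B^{0.9})$ curves. Since $0.9+5/9<1.46$, Lemma \ref{l:crude} shows that there are $O(B^{1.498})$ points in all.

The remaining points have $H(\phi_\ell(P))\ll B^{5/7}$, by Lemma \ref{l:moduli}(i). Let $\psi$ be the embedding of $X$ given by the Segre product of $\phi_\ell$ with the Veronese embedding of degree $15$. Its image has degree
$$
\big(15h+(h-\ell)\big)^2=990,
$$
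and our points satisfy $H(\psi(P))=H(P)^{15}H(\phi_\ell(P))\ll B^{110/7}$. Theorem \ref{t:det}, with $\Sigma$ empty, provides a $W$-covering of them in which
$$
W^2\ll B^{330/(7\sqrt{990})}=B^{\sqrt{110}/7}.
$$
By Lemma \ref{l:crude} the curves in this covering contribute $O(B^{4/3+\eps})$. The theorem follows, because
$$
1.498<\frac{\sqrt{110}}{7}=1.49829\ldots<\frac32-\frac1{600}.
$$

\subsection{Curves on the Fermat quartic}\label{s:geom}

In the rest of Section \ref{s:count} we take $X$ to be the surface \eqref{eq:fermat}. It contains exactly $48$ lines, and their classes span $\Pic(X_{\overline{\QQ}})\otimes\QQ$ (see \cite{SSvL} and \cite{ShSh}). The lines are
\begin{align*}
L_{\alpha,\beta}&:\ x=\alpha z,\ y=\beta w,\\
L'_{\alpha,\beta}&:\ x=\alpha w,\ y=\beta z,\\
L''_{\zeta,\xi}&:\ x=\zeta y,\ z=\xi w,
\end{align*}
where $\alpha^4=\beta^4=1$ and $\zeta^4=\xi^4=-1$. The rational ones are
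\begin{align*}
a_1&=L_{1,1}, & a_2&=L_{-1,-1}, & a_3&=L'_{1,-1}, & a_4&=L'_{-1,1},\\
b_1&=L_{1,-1}, & b_2&=L_{-1,1}, & b_3&=L'_{1,1}, & b_4&=L'_{-1,-1}.
\end{align*}
They form the intersection of $X$ with the quadric $x^2+y^2=z^2+w^2$, the $a_i$ belonging to one ruling and the $b_j$ to the other. So the $a_i$ are pairwise skew, as are the $b_j$, and each $a_i$ meets each $b_j$. Writing $a=\sum a_i$ and $b=\sum b_j$, we have the linear equivalence
\begin{equation}\label{eq:ab}
a+b\sim 2h.
\end{equation}
The group generated by sign changes and the exchange of $z$ and $w$ permutes these eight lines transitively. The map $y\mapsto-y$ exchanges $a$ and $b$.

We shall also need a pencil of quartic curves. We have
$$
x^4+y^4-z^4-w^4=E_1E_2+2E_3E_4,
$$
where
$$
E_1=x^2-y^2-z^2+w^2,\quad E_2=x^2-y^2+z^2-w^2,\quad E_3=xy-zw,\quad E_4=xy+zw.
$$
These four forms have no common zero, so that
$$
\pi=[E_1,2E_4]=[-E_3,E_2]:X\to\PP^1
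$$
is a morphism. If $D_{jk}$ denotes the locus $E_j=E_k=0$, then with $\mathrm{i}=\sqrt{-1}$ we have
\begin{align*}
D_{13}&=a_1+a_2+L'_{\mathrm{i},-\mathrm{i}}+L'_{-\mathrm{i},\mathrm{i}}, &
D_{14}&=b_1+b_2+L'_{\mathrm{i},\mathrm{i}}+L'_{-\mathrm{i},-\mathrm{i}},\\
D_{24}&=a_3+a_4+L_{\mathrm{i},\mathrm{i}}+L_{-\mathrm{i},-\mathrm{i}}, &
D_{23}&=b_3+b_4+L_{\mathrm{i},-\mathrm{i}}+L_{-\mathrm{i},\mathrm{i}}.
\end{align*}
Here $D_{13}$ and $D_{24}$ are the fibres of $\pi$ above $[0,1]$ and $[1,0]$. Let $D$ be their class. Then $D_{14}$ and $D_{23}$ are disjoint divisors of class $2h-D$. It follows that
$$
D^2=0,\qquad D\cdot a_i=0,\qquad D\cdot b_j=2.
$$

\begin{lemma}\label{l:pic}
The class of any curve defined over $\QQ$ lies in the $\QQ$-span $\Pi$ of $D$ and the eight rational lines.
\end{lemma}

\begin{proof}
The class is Galois invariant, and so is a rational combination of sums of Galois orbits of lines. We check that each such sum lies in $\Pi$, noting that $h\in\Pi$ by \eqref{eq:ab}.

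If exactly one of $\alpha,\beta$ is real, then $L_{\alpha,\beta}$, its conjugate and two rational lines make up a plane section. The same holds for $L'_{\alpha,\beta}$. If neither is real, then the orbit and two rational lines make up one of the divisors $D_{jk}$. Finally, the lines $L''_{\zeta,\xi}$ fall into four orbits, given by $\xi=\pm\zeta$ and $\xi=\pm\zeta^{-1}$. These lie on the quadrics $xw=\pm yz$ and $xz=\pm yw$, respectively. The rest of the intersection with $X$ consists of the four lines $L_{\alpha,\pm\alpha}$ in the first case, and of the four lines $L'_{\alpha,\pm\alpha}$ in the second. These are unions of orbits that have already been treated.
\end{proof}

\begin{lemma}\label{l:class}
Let $C$ be a curve of positive genus, and let $n_j=(h-b_j)\cdot C$ be the degree of $\phi_{b_j}$ on $C$. Then one of the following holds:
\begin{enumerate}[(i)]
\item $C$ is a plane cubic;
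\item $C$ is a fibre of $\pi$;
\item every $n_j$ is positive and $n_1+n_2+n_3+n_4\geq10$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that neither (i) nor (iii) holds. Then $C$ has degree at least $4$, so that no $\phi_{b_j}$ is constant on $C$. As the genus is positive, we have $n_j\geq2$ for each $j$. By \eqref{eq:ab},
$$
9\geq n_1+\dots+n_4=2h\cdot C+a\cdot C.
$$
Hence $h\cdot C=4$ and $a\cdot C\leq1$. In particular $C$ is not a plane section. A non-planar quartic curve has arithmetic genus at most $1$, and so $C^2=0$ by adjunction.

Put $\alpha_i=a_i\cdot C$ and $\beta_j=b_j\cdot C=4-n_j$. Up to the order of the entries in each block, $(\alpha_1,\dots,\alpha_4;\beta_1,\dots,\beta_4)$ is
$$
(0,0,0,0;2,2,2,2)\quad\text{or}\quad(1,0,0,0;2,2,2,1).
$$
The intersection matrix of the eight rational lines has eigenvalue $2$ on $a+b$, eigenvalue $-6$ on $a-b$, and eigenvalue $-2$ on the differences $a_i-a_j$ and $b_i-b_j$. Their span $\Pi_0$ is therefore non-degenerate, and the orthogonal projection $C_0$ of $C$ to $\Pi_0$ satisfies
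$$
C_0^2=(\bar\alpha+\bar\beta)^2-\frac{(\bar\alpha-\bar\beta)^2}{3}-\frac12\sum_i(\alpha_i-\bar\alpha)^2-\frac12\sum_j(\beta_j-\bar\beta)^2,
$$
where $\bar\alpha$ and $\bar\beta$ are the means of the two blocks. This equals $8/3$ in the first case and $5/2$ in the second.

The class $D$ has the same intersection numbers as in the first case. Thus $D=D_0+\Theta$, with $D_0\in \Pi_0$ and $\Theta$ orthogonal to $\Pi_0$, where $D_0^2=8/3$ and $\Theta^2=-8/3$. Lemma \ref{l:pic} gives $C=C_0+t\Theta$ for some $t\in\QQ$, and $C^2=0$ gives $t^2=3C_0^2/8$. In the second case $t^2=15/16$, which is impossible. In the first case $C_0=D_0$ and $t=\pm1$. Since $C\cdot D=8(1-t)/3$ is an integer, we must have $C\cdot D=0$. So $C$ is contained in a fibre of $\pi$, and it is the whole fibre because it has degree $4$.
\end{proof}

\subsection{Points on the exceptional pencils}

The curves in the first two cases of Lemma \ref{l:class} can be treated directly. We use the coordinates
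$$
t_1=x-z,\quad t_2=x+z,\quad t_3=w-y,\quad t_4=w+y,
$$
in which $X$ is given by $t_1t_2(t_1^2+t_2^2)=t_3t_4(t_3^2+t_4^2)$.

\begin{lemma}\label{l:cubics}
Any $J$ irreducible plane cubics on $X$ that are defined over $\QQ$ together contain $O(B^{4/3+\eps}+JB^\eps)$ points of $U(\QQ)$ with height at most $B$.
\end{lemma}

\begin{proof}
By symmetry we need only consider the fibres of $\phi_{a_1}$, where $a_1$ is the line $t_1=t_3=0$. On such a fibre we have $(t_1,t_3)=t(\lambda,\mu)$, for fixed coprime integers $\lambda,\mu$, and
$$
t^2(\lambda^3t_2-\mu^3t_4)=\mu t_4^3-\lambda t_2^3.
$$
Put $T=\max\{|\lambda|,|\mu|\}$, which we may assume to be at most $2B$. The two binary forms in $t_2,t_4$ have resultant $\pm\lambda\mu(\lambda^8-\mu^8)$. This is non-zero, since the fibre is irreducible.

We take $(t,t_2,t_4)$ to be primitive, with entries at most $2B$ in size. As the point is not on $a_2$, we may write $(t_2,t_4)=e(s_1,s_2)$ with $e\geq1$ and $\bs$ primitive. Since $\gcd(e,t)=1$, there is an integer $k$ such that
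$$
\lambda^3s_1-\mu^3s_2=ke^2,\qquad \mu s_2^3-\lambda s_1^3=kt^2.
$$
Then $k$ divides the resultant, so it is non-zero and takes $O(B^\eps)$ values. Moreover $\bs$ determines the point in at most two ways.

Fix $k$ and suppose that $Z\leq e<2Z$. Then $\bs$ lies in the lattice defined by $k\mid\lambda^3s_1-\mu^3s_2$, which has determinant $|k|$, and in the region
$$
|\bs|\leq 2B/Z,\qquad |\lambda^3s_1-\mu^3s_2|\leq4|k|Z^2,
$$
which has area $O(|k|BZ/T^3)$. A lattice $\Gamma\subset \ZZ^2$ has $O(1+\area(\Omega)/\det\Gamma)$ primitive vectors in a symmetric convex body $\Omega$ (see the start of Section \ref{s:hilbert}). The number of $\bs$ is therefore
$$
\ll1+\min\left\{\frac{BZ}{T^3},\frac{B^2}{Z^2}\right\}\leq1+\frac{B^{4/3}}{T^2}.
$$
Summing over $k$ and over dyadic values of $Z$, we see that the fibre contributes $O(B^\eps(1+B^{4/3}T^{-2}))$. The sum of $T^{-2}$ over all $[\lambda,\mu]$ with $T\leq 2B$ is $O(\log B)$, and the lemma follows.
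\end{proof}

For the fibres of $\pi$ we appeal to a theorem of Naccarato \cite[Thm.~1.1]{Nac}. It provides absolute constants $c_0,c_1$ with the following property. Let $E$ be an elliptic curve $\eta^2=\xi^3+A_2\xi^2+A_4\xi+A_6$ over $\QQ$ with a rational point of order $2$, and let $H(E)=H([1,A_2,A_4,A_6])$. Then $E$ has at most $Z^{c_1/\log\log Z}$ rational points with $H(\xi)\leq Z$, whenever $Z\geq\max\{\mathrm{e}^{\mathrm{e}},(\mathrm{e}H(E))^{c_0}\}$.

\begin{lemma}\label{l:quartics}
An irreducible fibre of $\pi$ contains $O(B^\eps)$ points of $U(\QQ)$ with height at most $B$, uniformly in the fibre.
\end{lemma}

\begin{proof}
We may assume that there is at least one such point. The fibre then lies above $[1,c]$, for some $c\in\QQ^*$ of height $O(B^2)$. Its equations $cE_1=2E_4$ and $E_2=-cE_3$ read
$$
t_2(t_4-ct_1)=t_3(t_1+ct_4),\qquad t_1^2+ct_1t_4-t_4^2=t_3^2+ct_2t_3-t_2^2.
$$
Away from the line $b_1$ we have $(t_1,t_4)\neq(0,0)$. The first equation gives
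$$
(t_3,t_2)=k(t_4-ct_1,\,t_1+ct_4),
$$
for a rational number $k$ of height $B^{O(1)}$. With $c'=c^3+3c$, the second equation becomes
$$
(1+k^2)(t_1^2-t_4^2)+(c+c'k^2)t_1t_4=0.
$$
Thus $k$ determines the point in at most two ways. Furthermore the discriminant
$$
(c'^2+4)k^4+(2cc'+8)k^2+c^2+4
$$
of this quadratic form is a square. It follows that $\xi=(c'^2+4)k^2$ is the first coordinate of a rational point on
$$
\eta^2=\xi\big(\xi^2+(2cc'+8)\xi+(c^2+4)(c'^2+4)\big).
$$
The quadratic factor has non-zero constant term and discriminant $-16(c-c')^2\neq0$. So this is an elliptic curve, on which $(0,0)$ has order $2$. Both the curve and $\xi$ have height $B^{O(1)}$, and the result follows from Naccarato's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{t:fermat}}

We begin by comparing the heights of a point under several fibrations in order to select the favourable ones, a device used for conic bundles in \cite{HB97} and \cite[\S3.1]{BSJ}. By \eqref{eq:ab}, the classes $h-\ell$ for the eight rational lines add up to $6h$. Functoriality of heights therefore gives
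\begin{equation}\label{eq:product}
\prod_{i=1}^4H(\phi_{a_i}(P))\prod_{j=1}^4H(\phi_{b_j}(P))\asymp H(P)^6.
\end{equation}
One of the two products is thus $\gg B^3$. In view of the symmetry $y\mapsto-y$, it is enough to count the points for which this is true of the first. By Lemma \ref{l:moduli}(i), these points lie in cells for the skew lines $a_1,\dots,a_4$ of modulus $Q\ll B$.

Theorem \ref{t:cover} gives a $W$-covering of each such cell, with
$$
W\ll B^{\sqrt6/4}Q^{\sqrt6/8-1/\sqrt2}.
$$
It follows from \eqref{eq:cells} that
\begin{equation}\label{eq:sums}
\sum W^2\ll B^{\theta+\eps},\quad
\sum W\ll B^{(1+\theta)/2+\eps},\quad
\sum WQ^{-1/5}\ll B^{(1+\theta)/2-1/5+\eps},
\end{equation}
where the sums are over the cells with $Q\ll B$. The first estimate accounts for the points that are not on the curves of the coverings. By the second estimate, Section \ref{s:small} and Lemmas \ref{l:cubics} and \ref{l:quartics}, the curves of genus $0$, the plane cubics and the fibres of $\pi$ contribute
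$$
\ll B^{4/3+\eps}+B^{(1+\theta)/2+\eps}\ll B^{\theta+\eps}.
$$

It remains to treat a curve $C$ as in Lemma \ref{l:class}(iii), belonging to the covering of a cell $S$ with parameters $q_i,R_i$ and modulus $Q$. We claim that
\begin{equation}\label{eq:claim}
\#(C\cap S)\ll B^\eps(B^4/Q^2)^{1/10}.
\end{equation}
At the cost of a factor $O((\log B)^4)$, we may restrict attention to the set $S'$ of points in $C\cap S$ with $K_j/2<H(\phi_{b_j}(P))\leq K_j$ for $1\leq j\leq4$, where $1\leq K_j\ll B$. We may assume that $S'$ is non-empty. Then \eqref{eq:product} and Lemma \ref{l:moduli}(i) yield
$$
K_1K_2K_3K_4\asymp B^2Q.
$$

Fix $j$. Since $b_j$ meets every $a_i$, Lemma \ref{l:moduli}(iii) supplies primitive linear forms $\Lambda_1,\dots,\Lambda_4$ with the following property. For $P\in S'$, a primitive representative of $\phi_{b_j}(P)$ lies in the lattice
$$
\Gamma=\{\bs\in\ZZ^2: q_i\mid N_0\Lambda_i(\bs)\text{ for }1\leq i\leq4\},
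$$
and in a region $\Omega$ defined by $|\bs|\leq K_j$ and $\Lambda_i(\bs)\ll K_j/R_i$ for $1\leq i\leq 4$. The determinant of $\Gamma$ is a multiple of $q_i/\gcd(q_i,N_0)$ for each $i$. Hence Lemma \ref{l:moduli}(ii) gives
$$
\det\Gamma\gg q_1q_2q_3q_4,\qquad \area(\Omega)\ll\frac{K_j^2}{\max_iR_i}\ll\frac{K_j^2}{R_1R_2R_3R_4}.
$$
Applying Theorem \ref{t:hilbert}, with $B$ replaced by a constant multiple of itself, we obtain
$$
\#S'\ll B^\eps(1+K_j^2/Q)^{1/n_j}\qquad(1\leq j\leq4).
$$
If $K_j^2\leq Q$ for some $j$, then $\#S'\ll B^\eps$. Otherwise we raise the $j$th bound to the power $n_j$ and multiply, to get
$$
(\#S')^{n_1+\dots+n_4}\ll B^\eps\frac{(K_1K_2K_3K_4)^2}{Q^4}\ll \frac{B^{4+\eps}}{Q^2}.
$$
Since $n_1+\dots+n_4\geq10$ and $Q\ll B$, this proves \eqref{eq:claim}.

By \eqref{eq:claim} and the third estimate in \eqref{eq:sums}, the curves of this last type contribute $O(B^{(1+\theta)/2+1/5+\eps})$ in total. The exponent is less than $\theta+\eps$, because $\theta>7/5$. This completes the proof of Theorem \ref{t:fermat}.

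\section{Determinants}\label{s:det}

This section contains the proof of Theorem \ref{t:det}. The use of all small primes in one determinant, and the chain of auxiliary curves in Section \ref{s:chain}, are due to Salberger \cite{Sal}. Browning and Verzobio \cite{BV} have shown how his method can be made to profit from a congruence condition of a different kind. Our additional input is the even case of Lemma \ref{l:local}.

Implied constants may now depend on $\psi$ and $A$. The hypotheses of Theorem \ref{t:det} persist when $B$ is increased, so we may assume that $B$ is sufficiently large. We put $c=2\sqrt2/3$.

\subsection{Local estimates}

\begin{lemma}\label{l:local}
Let $g_1,\dots,g_s\in\QQ_\nu[[Y_1,Y_2]]$ have norm at most $1$, and let $\YY_1,\dots,\YY_s\in\overline{\QQ}_\nu^2$ satisfy $|\YY_j|_\nu\leq\varrho<1$. Put $\omega=s!$ if $\nu=\infty$ and $\omega=1$ otherwise. Then
$$
|\det(g_i(\YY_j))|_\nu\leq\omega\,\varrho^{cs^{3/2}-2s}.
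$$
If all the $g_i$ are even, then $c$ may be replaced by $c\sqrt2=4/3$.
\end{lemma}

\begin{proof}
Expand each row into monomials. This expresses the determinant as a convergent combination of determinants $\det(m_i(\YY_j))$, in which $m_1,\dots,m_s$ are monomials. The absolute values of the coefficients have sum at most $1$ if $\nu=\infty$, and supremum at most $1$ otherwise. Such a determinant vanishes unless the $m_i$ are distinct, and its absolute value is at most $\omega\varrho^{\sum\deg m_i}$.

There are at most $(k+2)^2/2$ monomials of degree at most $k$, and at most $(k+2)^2/4$ of them have even degree. So if distinct monomials are arranged by degree, the $j$th has degree at least $\sqrt{2j}-2$. If they are all even, it has degree at least $2\sqrt j-2$. The lemma follows, since $\sum_{j\leq s}\sqrt j\geq\frac23s^{3/2}$.
\end{proof}

\subsection{Auxiliary divisors}

Choose an integer $N_1\ll1$ such that $F=0$ defines a smooth scheme over $\ZZ[1/N_1]$ to which $\psi$ extends. For $p\nmid N_1$ the Lang--Weil estimate gives
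\begin{equation}\label{eq:LW}
\#X(\FF_p)=p^2+O(p^{3/2}).
\end{equation}
Let $k$ be a square-free integer coprime to $N_1q$. By a \emph{class modulo $k$} we mean the set of points of $S$ that have a prescribed reduction in $X(\FF_p)$ for each $p\mid k$.

\begin{lemma}\label{l:aux}
Suppose that $\log k\ll\log B$. Then each class modulo $k$ is contained in an effective divisor on $X$ of degree $O(1+B^\eps W/k)$.
\end{lemma}

\begin{proof}
Let $m=m_0+\lceil B^\eps W/k\rceil$, where $m_0\ll1$ is a large integer. Choose monomials $M_1,\dots,M_s$ of degree $m$ forming a basis for the degree $m$ part of the homogeneous coordinate ring of $\psi(X)$. Then $s=dm^2/2+O(m)$, so that
\begin{equation}\label{eq:ms}
m=\sqrt{2s/d}+O(1).
\end{equation}
Let $P_1,\dots,P_s$ be points of the class, and let $\zz_j$ be a primitive integer representative of $\psi(P_j)$. We claim that the integer
$$
\Delta=\det(M_i(\zz_j))
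$$
vanishes. Granting this, some non-trivial linear combination of the $M_i$ vanishes on the image of the whole class. It does not vanish identically on $\psi(X)$, and so pulls back to a divisor of degree $O(m)$, as required.

Suppose then that $\Delta\neq0$. We have the trivial bounds $|\Delta|_\infty\leq s!T^{ms}$ and $|\Delta|_p\leq1$. If $\nu\in\Sigma$, then
$$
\zz_j=\lambda_j\big(f_0(\YY_j),\dots,f_M(\YY_j)\big)
$$
with $|\YY_j|_\nu\leq \rho_\nu$, in the notation of Section \ref{s:contract}. One of the $f_i$ is equal to $1$, so that $\lambda_j$ is a coordinate of $\zz_j$. The series $M_i(f_0,\dots,f_M)$ are even and have norm at most $1$. Lemma \ref{l:local} therefore improves the trivial bound at $\nu$ by a factor
\begin{equation}\label{eq:node}
\rho_\nu^{c\sqrt2\,s^{3/2}-2s}.
\end{equation}

Next let $p\nmid N_1q$. The completed local ring of our model at a point $\xi\in X(\FF_p)$ is $\ZZ_p[[Y_1,Y_2]]$. On the points reducing to $\xi$, the morphism $\psi$ is thus given by power series over $\ZZ_p$, one of them equal to $1$, evaluated at points of $(p\ZZ_p)^2$. Let $s_\xi$ be the number of $j$ for which $P_j$ reduces to $\xi$, and let $n_p$ be the number of $\xi$ with $s_\xi>0$. We take the Laplace expansion of $\Delta$ along the corresponding groups of columns, and apply the first part of Lemma \ref{l:local} to each minor. By H\"older's inequality this gives
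\begin{equation}\label{eq:smooth}
\ord_p\Delta\geq\sum_\xi\big(cs_\xi^{3/2}-2s_\xi\big)\geq cs^{3/2}n_p^{-1/2}-2s.
\end{equation}
We use this for the primes $p\mid k$, where $n_p=1$, and for the primes $p\leq\sqrt s$ with $p\nmid N_1qk$. Since $\log(N_1qk)\ll\log B$, the sum of $(\log p)/p$ over $p\mid N_1qk$ is $O(\log\log B)$. Hence \eqref{eq:LW} and Mertens' theorem give
$$
\sum_{\substack{p\leq\sqrt s\\ p\nmid N_1qk}}\frac{\log p}{\sqrt{n_p}}\geq\log\sqrt s-O(\log\log B).
$$
We also have $\sum_{p\leq\sqrt s}\log p\ll\sqrt s$ and $\log s!\ll s^{3/2}$.

Inserting \eqref{eq:node} and \eqref{eq:smooth} into the product formula for $\Delta$, we obtain
$$
cs^{3/2}\log\big(k\rho^{-\sqrt2}\sqrt s\big)\leq ms\log T+O\big(s^{3/2}\log\log B+s\log B\big).
$$
We divide by $cs^{3/2}$ and use \eqref{eq:ms}, noting that $c^{-1}\sqrt{2/d}=3/(2\sqrt d)$. The result is
$$
\log m\leq\log(W/k)+O\left(\log\log B+\frac{\log B}{m}\right).
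$$
If $m_0$ and $B$ are large enough in terms of $\eps$, the error term is less than $\eps\log B$. This contradicts the choice of $m$, and so $\Delta=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:det}}\label{s:chain}

Choose distinct primes $p_1,p_2,\dots$ in $(B^\eps,2B^\eps]$ which do not divide $N_1q$, and put $k_0=1$ and $k_j=p_1\cdots p_j$. We stop at the first index $t$ for which $k_t\geq B^\eps W$. Since $\log W$ and $\log q$ are $O(\log B)$, we have $t\ll1$, and enough primes are available when $B$ is large. By \eqref{eq:LW} there are $O(k_j^2)$ classes modulo $k_j$.

For each $j\leq t$ and each class $S'$ modulo $k_j$, fix a divisor $Y_j(S')$ containing $S'$, as in Lemma \ref{l:aux}. Its degree is $O(B^\eps W/k_j)$ if $j<t$, and $O(1)$ if $j=t$.

Let $P\in S$, and let $S=S_0\supset S_1\supset\dots\supset S_t$ be the classes containing $P$. Choose an irreducible component $C$ of $Y_t(S_t)$ over $\overline{\QQ}$ which passes through $P$. It has degree $O(1)$. If $C$ is a component of $Y_0(S)$, then it belongs to a fixed list of $O(B^\eps W)$ curves.

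Otherwise there is an index $j<t$ such that $C$ is a component of $Y_{j+1}(S_{j+1})$ but not of $Y_j(S_j)$. Then $P$ lies in the intersection of $Y_j(S_j)$ with the union of those components of $Y_{j+1}(S_{j+1})$ that it does not contain. This intersection depends only on $j$ and $S_{j+1}$, and by B\'ezout's theorem it has $O((B^\eps W/k_j)^2)$ points. The number of points $P$ of this second kind is therefore
$$
\ll\sum_{j<t}k_{j+1}^2\left(\frac{B^\eps W}{k_j}\right)^2\ll B^{4\eps}W^2.
$$

Finally, if a curve in our list is not defined over $\QQ$, then its rational points also lie on a distinct conjugate curve, so there are $O(1)$ of them. Such curves may be removed from the list at the cost of $O(B^\eps W)$ further points. This proves Theorem \ref{t:det}.

\section{Covers of the projective line}\label{s:hilbert}

We end by proving Theorem \ref{t:hilbert}. The argument is Heath-Brown's $p$-adic determinant method \cite{HB02}, applied to a curve in $\PP^1\times\PP^1$. Implied constants may depend on $\delta$. Note that $n\ll1$, and that we may take $B$ to be large.

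If $\Gamma\cap\Omega$ lies in a line through the origin, then it represents at most one point of $\PP^1$ and the theorem is trivial. Otherwise the successive minima of $\Gamma$ with respect to $\Omega$ satisfy $\lambda_1\leq\lambda_2\leq1$. As the rank is $2$, they are attained by a basis $\mathbf{e}_1,\mathbf{e}_2$ of $\Gamma$, and Minkowski's second theorem gives $\lambda_1\lambda_2V\asymp1$. If $\bs=\sigma_1\mathbf{e}_1+\sigma_2\mathbf{e}_2$ lies in $\Omega$, then
$$
|\sigma_1|\det\Gamma=|\det(\bs,\mathbf{e}_2)|\ll\lambda_2\area(\Omega),
$$
so that $\sigma_1\ll1/\lambda_1$. Similarly $\sigma_2\ll1/\lambda_2$. Thus there are $K_1,K_2\geq1$ such that
\begin{equation}\label{eq:K}
|\sigma_1|\leq K_1,\qquad|\sigma_2|\leq K_2,\qquad K_1K_2\ll V\ll B^2.
\end{equation}
Let $\sigma:C\to\PP^1$ be $\phi_\ell$ followed by this change of basis. It has degree $n$. At each point to be counted, $\sigma$ has coprime coordinates satisfying \eqref{eq:K}.

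By the primitive element theorem there are integral linear forms $\eta_1,\eta_2$ in $x_0,\dots,x_3$, with coefficients $O(1)$, such that $\sigma$ and $\eta=[\eta_1,\eta_2]$ generate the function field of $C$. Indeed, we may take $\eta_2$ to be a coordinate that does not vanish on $C$, and the coefficients of $\eta_1$ then need only avoid $\binom n2$ proper subspaces. The map $(\sigma,\eta)$ takes $C$ birationally onto a curve
$$
G(\sigma_1,\sigma_2;\eta_1,\eta_2)=0
$$
in $\PP^1\times\PP^1$. Here $G$ is a primitive, absolutely irreducible integral form of bidegree $(n',n)$, with $n'\leq\delta$. The map is defined at all but $O(1)$ points of $C$ and has fibres of size $O(1)$. It therefore suffices to bound the number of non-singular rational points on $G=0$ whose primitive coordinates satisfy \eqref{eq:K} and $\eta_1,\eta_2\ll B$.

We may assume that there are more than $2nn'$ such points. By B\'ezout's theorem, $G$ is then the only form of its bidegree that vanishes on them, up to a scalar. Cramer's rule shows that its coefficients are $B^{O(1)}$. At each of our points, some partial derivative of $G$ is therefore a non-zero integer of size $B^{O(1)}$. Put
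$$
Z=(K_1K_2)^{1/n}B^\eps.
$$
Since $Z\geq B^\eps$, we can choose $O(1)$ primes in $(Z,2Z]$ whose product exceeds all of these integers in size. Each point then has non-singular reduction modulo one of the primes. For each such prime $p$ there are $O(p)$ points on $G=0$ over $\FF_p$. Thus it is enough to show that $O(1)$ of our points reduce to any given non-singular point modulo $p$.

Fix an integer $m>4/\eps$ and put $s=n(m+1)$. Take $s$ points with the given reduction, and let $\Delta$ be the determinant of the values at these points of the monomials
$$
\sigma_1^i\sigma_2^{m-i}\eta_1^j\eta_2^{n-1-j}\qquad(0\leq i\leq m,\ 0\leq j<n).
$$
On the one hand, $\Delta\ll(K_1K_2)^{ms/2}B^{(n-1)s}$. On the other hand, Hensel's lemma shows that, after the coordinates have been scaled by $p$-adic units, the monomials are given on the residue class by power series over $\ZZ_p$ in a single parameter lying in $p\ZZ_p$. Expanding as in the proof of Lemma \ref{l:local}, we find that $p^{s(s-1)/2}$ divides $\Delta$. Since $s-1\geq nm$, a non-zero value of $\Delta$ would force
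$$
p\ll(K_1K_2)^{m/(s-1)}B^{2(n-1)/(s-1)}\leq(K_1K_2)^{1/n}B^{\eps/2},
$$
which is false for large $B$.

Hence $\Delta$ always vanishes, and all the points with the given reduction are zeros of one non-zero form of bidegree $(m,n-1)$. This form is not divisible by $G$, which has degree $n$ in $\eta_1,\eta_2$. By B\'ezout's theorem there are $O(1)$ such points. The total number of points is therefore $O(Z)$, and Theorem \ref{t:hilbert} follows from \eqref{eq:K}.

\end{document}
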